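\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bW}{\mathbf W}
\newcommand{\bB}{\mathbf B}
\newcommand{\bA}{\mathbf A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tn}[1]{\lVert #1\rVert_{\mathrm{tr}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}
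\DeclareMathOperator{\Var}{Var}

\title{Symmetric hyperbolic systems with rough noise:\\ a threshold at Hurst parameter $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Uniqueness for symmetric hyperbolic systems with smooth coefficients is shown to fail for drivers of every H\"older exponent below one. For fractional Brownian drivers, almost sure well-posedness of all such systems is proved if $H\ge 1/2$, and disproved, with anomalous dissipation of energy, if $1/4<H<1/2$.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the Cauchy problem for a linear \emph{system} of first order,
\begin{equation}\label{eq:main}
\begin{cases}
\partial_t u(t,x)=\displaystyle\sum_{i=1}^d\Gamma_iu(t,x)\,\dot W^i_t&\text{in }(0,T)\times\T^n,\\[1mm]
u=u_0&\text{on }\{0\}\times\T^n,
\end{cases}
\qquad
\Gamma_i=\sum_{j=1}^nA_{ij}(x)\,\partial_j+C_i(x).
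\end{equation}
Here $u$ takes values in $\C^m$, the $m\times m$ matrices $A_{ij},C_i$ depend smoothly on $x$, and the $A_{ij}$ are Hermitian. We call $(\Gamma_i)$ a \emph{symmetric system}, and a \emph{conservative} one if also $\Gamma_i^*=-\Gamma_i$ for all $i$. The operators of Maxwell, Dirac and linear acoustics are of this form. When $W$ is $C^1$, the energy method of Friedrichs \cite{Fri54} solves \eqref{eq:main} in every Sobolev space, with constants that depend on the length of $W$.

Transport and continuity equations are the basic scalar examples, and for them the length of $W$ is irrelevant. Bellingeri, Djurdjevac, Friz and Tapia \cite{BDFT21} proved that they are well posed for every geometric rough path $\bW$, however small its H\"older exponent. This extended the level-two results of Bailleul--Gubinelli \cite{BG17} and Diehl--Friz--Stannat \cite{DFS17}. The programme of \cite{BG17} was proposed with symmetric systems in view, and our aim is to determine how much of it holds for them. There are no characteristics any more. Moreover the commutator $[\Gamma_i,\Gamma_j]$, which is the operator driven by the L\'evy area, has order two unless the principal symbols commute.

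Our negative results concern a single conservative system with $n=1$, $m=2$ and trigonometric coefficients. With the Pauli matrices $\sigma_1,\sigma_2,\sigma_3$, it is
\begin{equation}\label{eq:model}
\Gamma_a=\sigma_a\partial_x,\qquad \Gamma_{a+3}=R\,\Gamma_aR^{-1}\quad(a=1,2,3),\qquad R(x)=\begin{pmatrix}0&e^{\ii x}\\1&0\end{pmatrix}.
\end{equation}
Solutions are defined by a local expansion in iterated integrals, as in \cite{BG17,BDFT21}; see Definition~\ref{def:sol}. The first result says that there is no pathwise theory, not even in the Young regime.

\begin{thm}\label{thm:path}
There is a path $W\colon[0,1]\to\R^6$ with $|W_t-W_s|\le C|t-s|\log^2(e^2/|t-s|)$ for which the system \eqref{eq:model} has a solution with $u_0=0$ and $\|u_t\|_{L^2}=1$ for all $t\in(0,1]$.
\end{thm}

Typical paths behave much better than this one. Let $\bB$ be the canonical rough path over a $d$-dimensional fractional Brownian motion with Hurst parameter $H\in(1/4,1)$; for $H=1/2$ it is the Stratonovich lift. We write $\cH^r$ for the $L^2$-based Sobolev spaces.

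\begin{thm}\label{thm:good}
Let $H\ge1/2$, let $T>0$, and let $\Gamma_0,\dots,\Gamma_d$ be any symmetric system. On an event of probability one, the equation
\begin{equation}\label{eq:sto}
\dd u_t=\Gamma_0u_t\,\dd t+\sum_{i=1}^d\Gamma_iu_t\,\dd\bB^i_t
\end{equation}
has exactly one solution $u_t=U_tu_0$ on $[0,T]$ for every distribution $u_0$. For all $r\in\R$ and $q<\infty$,
\begin{equation}\label{eq:loss}
\E\sup_{t\le T}\|U_t\|^q_{\cH^{r+2n+2}\to\cH^r}<\infty .
\end{equation}
If the system is conservative, then in addition:
\begin{enumerate}
\item $U_t$ is unitary on $L^2$, and the loss $2n+2$ in \eqref{eq:loss} can be replaced by any $\varepsilon>0$;
\item on the same event, for every $u_0\in L^2$ and every sequence of smooth drivers converging to $\bB$ in the H\"older rough path metric, the classical solutions converge to $U_tu_0$ in $C([0,T];L^2)$.
\end{enumerate}
\end{thm}

No commutation or ellipticity assumption is made, and uniqueness holds path by path, without any adaptedness requirement. The restriction on $H$ is sharp. Let $L^2_+\subset L^2(\T;\C^2)$ consist of the functions with only positive frequencies.

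\begin{thm}\label{thm:bad}
Let $1/4<H<1/2$, and drive the system \eqref{eq:model} by $\bB$.
\begin{enumerate}
\item Let $0<s<\frac1{2H}-1$, $\eta>0$ and $u_0\in L^2_+$. There is a random variable $X$ with $\E X\le C(H,s,\eta)\|u_0\|_{L^2}^2$ such that, almost surely, some weak limit $u$ of the Galerkin approximations is a solution on $[0,\infty)$ and satisfies
\begin{equation}\label{eq:anom}
\int_0^T\|u_t\|_{\cH^s}^2\,\dd t\le X\,T^\eta\qquad\text{for all }T\ge1 .
\end{equation}
\item For every $T>0$, almost surely, there is a solution on $[0,T]$, bounded in $L^2$, with $u_0=0$ and $u_T\neq0$.
\end{enumerate}
\end{thm}

Each Galerkin approximation conserves the energy exactly. Yet by \eqref{eq:anom} the limit gains regularity, and the time average of its energy tends to zero, even if $u_0$ is a single Fourier mode. Taken together, Theorems~\ref{thm:good} and~\ref{thm:bad} show that, in the range where $\bB$ exists, \emph{all symmetric systems are almost surely well posed if and only if $H\ge1/2$.} We make no almost sure statement for $H\le1/4$, where there is no canonical lift.

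A heuristic explains the two thresholds. A $\gamma$-H\"older driver needs time $\lambda^{-1/\gamma}$ to move a wave of frequency $\lambda$ to a neighbouring frequency. A well chosen path makes all these moves in the same direction. It doubles $\lambda$ in time $\lambda^{1-1/\gamma}$, which is summable over dyadic $\lambda$ for every $\gamma<1$. A fractional Brownian path makes them diffusively and needs time $\lambda^{2-1/H}$, which is summable exactly when $H<1/2$.

The proofs do not construct this diffusion. Theorem~\ref{thm:good} rests on a bound for the mean of a linear rough differential equation which depends neither on the dimension nor on the skew-Hermitian parts of the coefficients (Proposition~\ref{prop:mean}). For Theorem~\ref{thm:bad} we resample the L\'evy area of $B$ at one time scale. The entropy which this produces in the covariance matrix of $u$ controls the variation of the energy spectrum at the matching frequency.

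\medskip
\noindent{\bf Relation to existing works:}
Besides \cite{BG17,DFS17,BDFT21}, the scalar theory includes \cite{CF09,DGHT19} and, with DiPerna--Lions drifts, \cite{GLN25,NV26}. Uniqueness is obtained there from characteristics, or from a doubling of variables that uses the scalar principal part. For Brownian noise, the energy method in $\cH^r$ meets the operator $[\Gamma_i,[\Gamma_i,\langle D\rangle^{2r}]]$, which has order $2r+1$ for general matrix symbols. The results for systems known to us, such as \cite{GGK15,Abo20}, are proved under structural hypotheses on the noise operators. To our knowledge Theorem~\ref{thm:good} is new also for $H=1/2$.

Theorem~\ref{thm:path} is in the tradition of the counterexamples of Colombini, De Giorgi, Jannelli, M\'etivier and Spagnolo \cite{CDS79,CJS87,CM15}. In those the symmetriser is irregular in time, whereas here it is the identity. Anomalous dissipation and regularisation are known for white-in-time noise in dyadic models \cite{BFM11} and in the Kraichnan model \cite{Row24,GGM24}, where the noise is irregular in space. In Theorem~\ref{thm:bad} they are caused by roughness in time alone.

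Several tools are borrowed. Lemma~\ref{lem:davie} is the a priori estimate of \cite{BG17,DGHT19} (for higher-order drivers see \cite{NV26}), and Lemma~\ref{lem:dual} is the duality argument of \cite{DFS17,BDFT21}. Section~\ref{ss:good} uses conjugation by weights in the manner of Davies \cite{Dav87}. Proposition~\ref{prop:mean} combines a representation by Ornstein--Uhlenbeck processes, as in \cite{CC98}, with a Dirichlet form bound of Kipnis--Varadhan type \cite{KV86}. Lemma~\ref{lem:ent} joins the logarithmic estimates of Boccardo--Gallou\"et \cite{BoG89} to the quantum Cram\'er--Rao inequality \cite{BC94}.

\subsection*{Notations}
The torus $\T^n=(\R/2\pi\Z)^n$ carries the normalised Lebesgue measure. We put $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$ and $\|u\|_r=\|\langle D\rangle^ru\|_{L^2}$, the norm of $\cH^r$. For $\Lambda\in\mathbb N$, $\cP_\Lambda$ is the projection onto the frequencies $|\xi|\le\Lambda$. The operator, Hilbert--Schmidt and trace norms are written $\|\cdot\|$, $\|\cdot\|_{\rm HS}$ and $\tn{\cdot}$. Constants $C$ may change from line to line and never depend on $\Lambda$. Geometric rough path always means weakly geometric rough path.

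\section{Rough paths}

\subsection{Geometric rough paths}
We refer to \cite{Lyo98,FV10} for the facts in this subsection. Fix $\gamma\in(0,1)$ and $N=\lfloor1/\gamma\rfloor$. A geometric $\gamma$-H\"older rough path on an interval $J$ consists of numbers $\bW^w_{st}$, indexed by $s\le t$ in $J$ and by words $w$ of length $|w|\le N$, with $\bW^\emptyset_{st}=1$. They satisfy Chen's relation $\bW^w_{st}=\sum_{w=ab}\bW^a_{sv}\bW^b_{vt}$ and the shuffle relations, and
\[
\|\bW\|_{\gamma;J}=\max_{1\le|w|\le N}\ \sup_{s<t}\frac{|\bW^w_{st}|^{1/|w|}}{|t-s|^\gamma}<\infty .
\]
By Lyons' extension theorem, $\bW^w$ is defined for all words, obeys the same relations, and
\begin{equation}\label{eq:ext}
|\bW^w_{st}|\le C_{|w|}\big(\|\bW\|_{\gamma;J}|t-s|^\gamma\big)^{|w|}.
\end{equation}

Given operators $\Gamma_i$ and a word $w=i_1\cdots i_k$, we put
\[
\Gamma_w=\Gamma_{i_k}\cdots\Gamma_{i_1},\qquad \bA^k_{st}=\sum_{|w|=k}\bW^w_{st}\,\Gamma_w,\qquad \bA^0_{st}=\id .
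\]
Let $\tilde\bA^k$ be built in the same way from the \emph{dual system} $\tilde\Gamma_i=-\Gamma_i^*$, which is symmetric if $(\Gamma_i)$ is. Let $\ad_i\rho=\Gamma_i\rho+\rho\Gamma_i^*$ and $\ad_w=\ad_{i_k}\cdots\ad_{i_1}$. For $l\ge1$ we have
\begin{gather}
\bA^l_{st}=\sum_{j+k=l}\bA^j_{vt}\bA^k_{sv},\qquad\qquad \sum_{j+k=l}(\tilde\bA^k_{st})^*\bA^j_{st}=0,\label{eq:chen}\\
\sum_{j+k=l}\bA^j_{st}\,\rho\,(\bA^k_{st})^*=\sum_{|w|=l}\bW^w_{st}\ad_w\rho .\label{eq:shuffle}
\end{gather}
The first identity is Chen's relation. The second is the antipode formula: the inverse of $\bW_{st}$ has coefficients $(-1)^k\bW_{st}^{i_k\cdots i_1}$. For the third, expand $\ad_w\rho$ as the sum of $\Gamma_a\rho\,\Gamma_b^*$ over all splittings of $w$ into two complementary subwords $a,b$, and use the shuffle relations.

\subsection{Fractional rough paths}
When the driver is a fractional Brownian motion $B$, we fix $\gamma\in(1/4,H)$. The iterated integrals of the dyadic piecewise linear interpolations of $B$ converge almost surely, in $1/\gamma$-variation, to a geometric $\gamma$-H\"older rough path $\bB$; see \cite{CQ02} and \cite[Chapter 15]{FV10}. The norm $\|\bB\|_{\gamma;[0,1]}$ has Gaussian tails. The law of $\bB$ is invariant under time shifts, time reversal and the usual scaling. In \eqref{eq:sto} we adjoin the component $B^0_t=t$ by Young integration and keep the name $\bB$.

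For $H<1/2$ we shall split off from $B$ a sequence of independent loops.

\begin{lem}\label{lem:loops}
Let $1/4<H<1/2$. There are $\psi_1,\psi_2\in C_c^\infty(0,1)$ and $c_0\neq0$ with the following property. For any $\tau>0$ and $t_0\ge0$, with $t_l=t_0+l\tau$, one can realise $B$ as
\[
B=Z+Y,\qquad Y_t=\tau^H\sum_{l\ge0}\sum_{\alpha=1,2}\zeta_l^\alpha\,\psi_\alpha\Big(\frac{t-t_l}\tau\Big),
\]
where the $\zeta_l^\alpha$ are independent standard Gaussian vectors in $\R^d$, independent of the process $Z$. Moreover, with $\zeta_l=(\zeta_l^1,\zeta_l^2)$:
\begin{enumerate}
\item the increments of $\bB$ on $[0,t_l]$ are functions of $Z,\zeta_0,\dots,\zeta_{l-1}$, and those on $[t_l,t_{l+1}]$ are functions of $Z,\zeta_l$;
\item for letters $a\ne b$, the sign $\chi_l^{ab}=\sgn(\zeta_l^{1,a}\zeta_l^{2,b})$ satisfies
\[
\E\big[\chi_l^{ab}\,\bB^w_{t_lt_{l+1}}\,\big|\,Z\big]=c_0\tau^{2H}(\mathbf 1_{w=ab}-\mathbf 1_{w=ba})\qquad\text{for }|w|\le2 .
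\]
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\psi_1,\psi_2$ with $\vartheta=\int\psi_1\psi_2'\ne0$. For the decomposition we may assume $\tau=1$ and $d=1$. Let $\mu$ be a finite linear combination of Dirac masses. Since $B_0=Y_0=0$, we may add a multiple of $\delta_0$ and assume that $\mu$ has total mass zero. Then $\Var\mu(B)=c_H\int|\hat\mu(\omega)|^2|\omega|^{-1-2H}\dd\omega$. For a finite sum $h=\sum a_{l\alpha}\psi_\alpha(\cdot-t_l)$, Cauchy--Schwarz and $|\omega|^{1+2H}\le1+\omega^2$ give
\[
|\mu(h)|^2\le C\Var\mu(B)\int_\R(h^2+h'^2)\le C\Var\mu(B)\sum a_{l\alpha}^2 .
\]
The supremum of the left side over $\sum a_{l\alpha}^2\le1$ is $\Var\mu(Y)$. After multiplying the $\psi_\alpha$ by a small constant, the difference of the covariances of $B$ and $Y$ is therefore nonnegative definite. Let $Z$ be a centred Gaussian process with this covariance, independent of $Y$. It is continuous by Kolmogorov's criterion, and $Z+Y$ is a fractional Brownian motion.

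The interpolations of $Y$ converge in the Lipschitz norm, and translation of rough paths is continuous \cite[Section 9.4]{FV10}. Hence the lifted interpolations of $Z$ converge to a rough path $\mathbf Z$, which is a function of $Z$, and $\bB$ is the translate of $\mathbf Z$ by $Y$. This gives (1).

On $[t_l,t_{l+1}]$ the increment of $B$ equals that of $Z$, and
\[
\bB^{ij}_{t_lt_{l+1}}=\mathbf Z^{ij}_{t_lt_{l+1}}+(\text{a term linear in }\zeta_l)+\vartheta\tau^{2H}\big(\zeta_l^{1,i}\zeta_l^{2,j}-\zeta_l^{2,i}\zeta_l^{1,j}\big).
\]
The variable $\chi_l^{ab}$ is orthogonal to affine functions of $\zeta_l$, and $\E[\chi_l^{ab}\zeta_l^{1,i}\zeta_l^{2,j}]=\frac2\pi\mathbf 1_{i=a,j=b}$. This gives (2).
\end{proof}

\section{Linear rough differential equations}

This section contains three estimates in finite dimension. None of the constants depends on the dimension.

\subsection{Davie's expansion for Galerkin approximations}
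Let $(\Gamma_i)$ be a symmetric system and $\Gamma_i^\Lambda=\cP_\Lambda\Gamma_i\cP_\Lambda$. A \emph{Galerkin solution} is a solution, in the range of $\cP_\Lambda$, of the linear rough differential equation $\dd u=\sum_i\Gamma_i^\Lambda u\,\dd\bW^i$. We write $u_t=U^\Lambda_tu_0$, and extend $U_t^\Lambda$ by zero on the kernel of $\cP_\Lambda$. In the next lemma, $\bA^k$ is built from the $\Gamma_i^\Lambda$.

\begin{lem}\label{lem:davie}
Let $K\ge N$ and $r\in\R$. Let $u$ be a Galerkin solution on a compact interval $J$, and let $\|\bW\|_{\gamma;J}\le M$. For $0\le k\le K$ and $s<t$ in $J$,
\begin{equation}\label{eq:davie}
\Big\|u_t-\sum_{i=0}^k\bA^i_{st}u_s\Big\|_{r-k-1}\le C\,(M|t-s|^\gamma)^{k+1}\sup_{v\in J}\|u_v\|_r ,
\end{equation}
where $C$ does not depend on $\Lambda$, $M$ or $J$. If $\bW$ is random and the initial value is deterministic, the same holds with every norm $\|\cdot\|_{r'}$ replaced by that of $L^q(\Omega_M;\cH^{r'})$, where $\Omega_M=\{\|\bW\|_{\gamma;J}\le M\}$.
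\end{lem}

\begin{proof}
Let $E^k_{st}$ be the remainder on the left of \eqref{eq:davie}. Put $\ell=M|t-s|^\gamma$, $S=\sup_v\|u_v\|_r$ and
\[
\Theta=\sup_{s<t}\ell^{-K-1}\|E^K_{st}\|_{r-K-1}.
\]
For fixed $\Lambda$ we have $\Theta<\infty$, by the Euler estimate for linear equations in finite dimension. By \eqref{eq:ext}, $\bA^i_{st}$ maps $\cH^{r'}$ to $\cH^{r'-i}$ with norm at most $C\ell^i$.

Let $k<K$ and $\varepsilon\in(0,1)$. On the frequencies $\langle\xi\rangle>\varepsilon/\ell$ we estimate the terms of $E^k_{st}$ one by one. On the others we write $E^k_{st}=E^K_{st}+\sum_{k<i\le K}\bA^i_{st}u_s$. This gives
\begin{align*}
\|E^k_{st}\|_{r-k-1}&\le CS\sum_{i=0}^k\Big(\frac\ell\varepsilon\Big)^{k+1-i}\ell^i+\Big(\frac\varepsilon\ell\Big)^{K-k}\Theta\,\ell^{K+1}+CS\sum_{i=k+1}^K\Big(\frac\varepsilon\ell\Big)^{i-k-1}\ell^i\\
&\le(\varepsilon\Theta+C_\varepsilon S)\,\ell^{k+1}.
\end{align*}
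By Chen's relation, $E^K_{st}=E^K_{sv}+E^K_{vt}+\sum_{i=1}^K\bA^i_{vt}E^{K-i}_{sv}$. Taking for $v$ the midpoint of $[s,t]$, we obtain
\[
\Theta\le2^{1-(K+1)\gamma}\Theta+C\varepsilon\Theta+C_\varepsilon S .
\]
Since $(K+1)\gamma>1$, a small $\varepsilon$ yields $\Theta\le CS$, and \eqref{eq:davie} follows for all $k$. On $\Omega_M$ the bounds for $\bA^i_{st}$ are deterministic, so the same proof applies in $L^q(\Omega_M;\cH^{r'})$.
\end{proof}

\subsection{A bound on the mean}

\begin{prop}\label{prop:mean}
Let $H\ge1/2$. Let $M_0,\dots,M_d$ be operators on a finite-dimensional Hilbert space whose Hermitian parts $S_i=\frac12(M_i+M_i^*)$ satisfy $\|S_i\|\le\kappa$. Let $V$ solve $\dd V=\sum_{i=0}^dM_iV\,\dd\bB^i$ with $V_0=\id$. Then
\begin{equation}\label{eq:mean}
\|\E V_t\|\le2^d\exp\big(\kappa t+C_H\,d\,\kappa^2(t+t^2)\big),
\end{equation}
where $C_H$ depends only on $H$.
\end{prop}

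\begin{proof}
If $H=1/2$, then $\E V_t=\exp\big(tM_0+\frac t2\sum_{i\ge1}M_i^2\big)$. The claim follows from
\[
\operatorname{Re}\langle M_i^2v,v\rangle=\|S_iv\|^2-\|(M_i-S_i)v\|^2\le\kappa^2\|v\|^2 .
\]

Let $H>1/2$. The covariance of $\dot B^i$ is
\[
H(2H-1)|t|^{2H-2}=\int_0^\infty e^{-\theta|t|}\,\nu(\dd\theta),\qquad\nu(\dd\theta)=c\,\theta^{1-2H}\dd\theta .
\]
Both $\nu([0,1])$ and $\int_1^\infty\theta^{-1}\nu(\dd\theta)$ are finite. The latter is where $H>1/2$ is used.

For $p\in\mathbb N$ and $1\le j\le p^2$ put $\theta_j=j/p$ and $c_j^2=\nu([\theta_j-1/p,\theta_j))$. Let $X^{ij}$ be independent stationary Ornstein--Uhlenbeck processes with covariance $e^{-\theta_j|t|}$. We first prove \eqref{eq:mean}, uniformly in $p$, with $B$ replaced by the $C^1$ path $W$ defined by $W_0=0$ and $\dot W^i=\sum_jc_jX^{ij}$.

Condition on the slow part $b^i=\sum_{j\le p}c_jX^{ij}$, and put $X=(X^{ij})_{j>p}$. Let $V_{st}$ be the propagator from $s$ to $t$. For a vector $v$ define $G(s,x)=\E[V_{st}^*v\mid X_s=x,\,b]$. The process $X$ is an affine function of its starting point and has Gaussian tails. So $G$ is $C^1$ in $s$ and smooth in $x$, and $G$ and its derivatives grow at most exponentially in $x$. By the Markov property, $G(t,\cdot)=v$ and
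\[
-\partial_sG=\sum_{i\ge1,\,j>p}\theta_j\big(\partial_{ij}^2-x_{ij}\partial_{ij}\big)G+\Big(M_0+\sum_{i\ge1}b^i_sM_i+\sum_{i\ge1,\,j>p}c_jx_{ij}M_i\Big)^*G ,
\]
where $\partial_{ij}=\partial/\partial x_{ij}$. Take the real part of the scalar product with $G$ in $L^2$ of the standard Gaussian measure. Only the Hermitian parts $S_i$ remain. Gaussian integration by parts gives
\[
\langle x_{ij}S_iG,G\rangle=2\operatorname{Re}\langle S_i\partial_{ij}G,G\rangle\le2\kappa\|\partial_{ij}G\|\,\|G\| .
\]
Since $2\kappa c_j\|\partial_{ij}G\|\|G\|-\theta_j\|\partial_{ij}G\|^2\le\kappa^2c_j^2\theta_j^{-1}\|G\|^2$, we obtain
\[
-\frac12\frac{\dd}{\dd s}\|G\|^2\le\Big(\kappa+\kappa\sum_i|b^i_s|+d\kappa^2\int_1^\infty\theta^{-1}\nu(\dd\theta)\Big)\|G\|^2 .
\]
Now $\|\E[V_t^*v\mid b]\|\le\|G(0,\cdot)\|$. Each $b^i_s$ is Gaussian with variance $\nu([0,1])$, so by Jensen's inequality $\E\exp(\kappa\int_0^t|b^i_s|\dd s)\le2\exp(\kappa^2t^2\nu([0,1])/2)$. Gronwall's lemma and an average over $b$ give \eqref{eq:mean} for $W$.

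The covariance of $\dot W^i$ is bounded by that of $\dot B^i$, and converges to it off the diagonal as $p\to\infty$. Hence $W\to B$ in law in $C^{\gamma'}$ for $1/2<\gamma'<H$. By continuity of Young equations, $V_t$ converges in law. The map $\rho\mapsto V_t\rho V_t^*$ solves an equation of the same type in the Hilbert--Schmidt space, with $2\kappa$ in place of $\kappa$. Applying the bound just proved to this map shows that $\E\|V_t\|_{\rm HS}^2$ is bounded in $p$. So the means converge, and \eqref{eq:mean} holds for $B$.
\end{proof}

\subsection{An entropy inequality}
For $\varepsilon\in(0,1]$ and a nonnegative matrix $\rho$ with $\tr\rho\le1$, put
\[
\cS(\rho)=\tr\varphi(\rho),\qquad\varphi(y)=(y+\varepsilon)\log(1+y/\varepsilon)-y .
\]
The functional $\cS$ is invariant under unitary conjugation. Since $\varphi$ is convex and $\varphi(0)=\varphi'(0)=0$,
\begin{equation}\label{eq:entbound}
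0\le\cS(\rho)\le\varphi(1)\le2\log(1+1/\varepsilon).
\end{equation}

\begin{lem}\label{lem:ent}
Let $\rho$ be a random nonnegative matrix with $\tr\rho\le1$, and let $\bar\rho=\E\rho$. Let $\chi$ be a real random variable with $|\chi|\le1$ and $\E\chi=0$. For every orthogonal projection $\Pi$,
\[
\tn{\Pi\,\E[\chi\rho]\,\Pi}^2\le4\big(\tr(\Pi\bar\rho)+\varepsilon\tr\Pi\big)\big(\E\cS(\rho)-\cS(\bar\rho)\big).
\]
\end{lem}

\begin{proof}
Put $F=\E[\chi\rho]$. For $|t|\le1$ put $\rho_t=\bar\rho+tF=\E[(1+t\chi)\rho]$, so that $0\le\rho_t\le2\bar\rho$, and let $g(t)=\cS(\rho_t)$. Work in an eigenbasis of $\rho_t+\varepsilon$, with eigenvalues $\mu_a$. The Daleckii--Krein formula \cite[Section V.3]{Bha97} and the inequality between the logarithmic and arithmetic means give
\[
g''(t)=\sum_{a,b}|F_{ab}|^2\,\frac{\log\mu_a-\log\mu_b}{\mu_a-\mu_b}\ge\sum_{a,b}\frac{2|F_{ab}|^2}{\mu_a+\mu_b}.
\]
The same formula, in an arbitrary direction, shows that $\cS$ is convex. Let $A=\Pi A\Pi$ be Hermitian with $\|A\|\le1$, so that $A^2\le\Pi$. By Cauchy--Schwarz,
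\[
|\tr(FA)|^2\le g''(t)\tr\big((\rho_t+\varepsilon)A^2\big)\le2g''(t)\big(\tr(\Pi\bar\rho)+\varepsilon\tr\Pi\big).
\]
The supremum of the left side over $A$ is $\tn{\Pi F\Pi}^2$. Finally, Jensen's inequality for the probability densities $1\pm\chi$ gives
\[
\E\cS(\rho)-\cS(\bar\rho)\ge\tfrac12\big(g(1)+g(-1)\big)-g(0)\ge\tfrac12\inf_{|t|\le1}g''(t).\qedhere
\]
\end{proof}

\section{Rough hyperbolic systems}

\subsection{Solutions and duality}

\begin{defn}\label{def:sol}
Let $\bW$ be a geometric $\gamma$-H\"older rough path. A distribution-valued path $u$ is a \emph{solution} of $\dd u=\sum_i\Gamma_iu\,\dd\bW^i$ on $[0,T]$ if, for some $r\in\R$, it is bounded in $\cH^r$ and
\begin{equation}\label{eq:sol}
\Big\|u_t-\sum_{k=0}^N\bA^k_{st}u_s\Big\|_r\le C|t-s|^{(N+1)\gamma}\qquad(0\le s<t\le T).
\end{equation}
It is a \emph{smooth solution} if this holds for every $r$. A solution on $[0,\infty)$ is a solution on every $[0,T]$.
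\end{defn}

This class is large, which strengthens the uniqueness statement. The solutions in our counterexamples are bounded in $L^2$ and satisfy the full graded family of estimates, with remainder $O(|t-s|^{(k+1)\gamma})$ in $\cH^{-k-1}$ for each $k\le N$.

\begin{lem}\label{lem:dual}
If $u$ is a solution and $v$ is a smooth solution of the dual system, then $\langle u_t,v_t\rangle$ is constant. The same holds for Galerkin solutions.
\end{lem}

\begin{proof}
Insert \eqref{eq:sol} for $u$ and for $v$. Up to an error $O(|t-s|^{(N+1)\gamma})$,
\[
\langle u_t,v_t\rangle=\sum_{j+k\le N}\big\langle(\tilde\bA^k_{st})^*\bA^j_{st}u_s,v_s\big\rangle ,
\]
and the right side equals $\langle u_s,v_s\rangle$ by \eqref{eq:chen}. Since $(N+1)\gamma>1$, the pairing is constant.
\end{proof}

For a conservative system, $U_t^\Lambda$ is therefore unitary on the range of $\cP_\Lambda$. We call a family $(V_t)$ of operators on $L^2$ a \emph{Galerkin limit} if, along a subsequence, $U_t^\Lambda u_0\to V_tu_0$ weakly for all $t$ and all $u_0\in L^2$.

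\begin{prop}\label{prop:exist}
For a conservative system and any geometric rough path, every sequence $\Lambda\to\infty$ has a subsequence that yields a Galerkin limit. Each $V_t$ is a contraction, and $u_t=V_tu_0$ is a solution which satisfies \eqref{eq:davie} with $r=0$ and with $\|u_0\|_0$ in place of the supremum.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:davie} with $k=0$, the paths $U^\Lambda_tu_0$ are equicontinuous in $\cH^{-1}$. They are bounded in $L^2$, so the Arzel\`a--Ascoli theorem and a diagonal argument give the limit. For smooth $\phi$ we have $(\Gamma^\Lambda_w)^*\phi\to\Gamma_w^*\phi$ in $L^2$, so \eqref{eq:davie} passes to the limit.
\end{proof}

\subsection{Well-posedness for \texorpdfstring{$H\ge1/2$}{H at least 1/2}}\label{ss:good}

\begin{prop}\label{prop:moments}
Under the assumptions of Theorem~\ref{thm:good}, for all $r\in\R$ and $q<\infty$,
\[
\sup_\Lambda\ \E\sup_{t\le T}\|U^\Lambda_t\|^q_{\cH^{r+2n+2}\to\cH^r}<\infty .
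\]
\end{prop}

\begin{proof}
We start with a fixed time. For $r'\in\R$, the operator $V_t=\langle D\rangle^{r'}U_t^\Lambda\langle D\rangle^{-r'}$ solves a linear equation on the range of $\cP_\Lambda$, with coefficients
\[
M_i=\cP_\Lambda\langle D\rangle^{r'}\Gamma_i\langle D\rangle^{-r'}\cP_\Lambda .
\]
The operator $\Gamma_i+\Gamma_i^*$ is bounded on $L^2$, by symmetry. So is $[\langle D\rangle^{r'},\Gamma_i]\langle D\rangle^{-r'}$, because $\langle D\rangle^{r'}$ is scalar. Hence the Hermitian parts of the $M_i$ are bounded by some $\kappa$ independent of $\Lambda$.

Let $\mathcal V_t\rho=V_t\rho V_t^*$, acting on Hilbert--Schmidt operators. By the chain rule for geometric rough paths, $\mathcal V_t^{\otimes p}$ solves a linear equation whose coefficients have Hermitian parts bounded by $2p\kappa$. Put $G=\langle D\rangle^{-n}\cP_\Lambda$, whose Hilbert--Schmidt norm is bounded in $\Lambda$. Then
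\[
\|G^{1/2}V_tG^{1/2}\|_{\rm HS}^{2p}=\langle\mathcal V_tG,G\rangle_{\rm HS}^p=\big\langle\mathcal V_t^{\otimes p}G^{\otimes p},G^{\otimes p}\big\rangle .
\]
The right side is linear in $\mathcal V_t^{\otimes p}$. By Proposition~\ref{prop:mean}, its expectation is at most $C\|G\|_{\rm HS}^{2p}$. With $r'=r+1+n/2$ we obtain, for every $q$,
\begin{equation}\label{eq:fixedtime}
\sup_\Lambda\sup_{t\le T}\E\|U_t^\Lambda\|^q_{\cH^{r+1+n}\to\cH^{r+1}}<\infty .
\end{equation}

Next let $e$ be a Fourier basis vector of frequency $\xi$, and let $u_t=U_t^\Lambda e$. By \eqref{eq:fixedtime} and Lemma~\ref{lem:davie} with $k=0$,
\[
\|u_t-u_s\|_{L^q(\Omega_M;\cH^r)}\le CM|t-s|^\gamma\langle\xi\rangle^{r+1+n}\qquad(M\ge1).
\]
For $q>1/\gamma$, Kolmogorov's criterion bounds $\sup_t\|u_t\|_r$ in $L^q(\Omega_M)$ by $CM\langle\xi\rangle^{r+1+n}$. The Fourier coefficients of a unit vector of $\cH^{r+2n+2}$ are at most $\langle\xi\rangle^{-r-2n-2}$, and $\sum_\xi\langle\xi\rangle^{-n-1}<\infty$. So the variable $\Xi=\sup_t\|U_t^\Lambda\|_{\cH^{r+2n+2}\to\cH^r}$ satisfies $\|\Xi\|_{L^q(\Omega_M)}\le C_qM$. Finally,
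\[
\E\,\Xi^q\le\sum_{M\in\mathbb N}\|\Xi\|_{L^{2q}(\Omega_M)}^q\,\mathbb P\big(\|\bB\|_{\gamma;[0,T]}\ge M-1\big)^{1/2}\le C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:good}]
\emph{(Existence)} Let $\Xi_r^\Lambda$ be the supremum over $t$ in Proposition~\ref{prop:moments}. Define $\tilde U^\Lambda$ and $\tilde\Xi^\Lambda_r$ in the same way for the dual system. There are constants $c_{rq}>0$ such that
\[
X_\Lambda=\sum_{r\in\Z,\ q\in\mathbb N}c_{rq}\big(\Xi^\Lambda_r+\tilde\Xi^\Lambda_r\big)^q
\]
has expectation at most one for all $\Lambda$. By Fatou's lemma, $X=\liminf X_\Lambda$ is integrable. From now on we argue pathwise on the event $\{X<\infty\}$, and use only those $\Lambda$ for which $X_\Lambda\le X+1$.

For smooth $\phi$, Lemma~\ref{lem:davie} shows that $U^\Lambda_t\phi$ and $\tilde U_t^\Lambda\phi$ are bounded in $C^\gamma([0,T];\cH^r)$ for every $r$. Along a subsequence they converge in every $C([0,T];\cH^r)$, for all smooth $\phi$. The limits $U_t\phi$ and $\tilde U_t\phi$ are smooth solutions of the system and of its dual. For $r\in\Z$, the norms of $U_t$ and $\tilde U_t$ from $\cH^{r+2n+2}$ to $\cH^r$ are at most $((X+1)/c_{rq})^{1/q}$. So $U_t$ extends to all distributions. By \eqref{eq:davie} and density, $U_tu_0$ is a solution for every distribution $u_0$.

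\emph{(Uniqueness)} By duality, $U_t^*$ maps smooth functions to smooth functions, and $(U_t^\Lambda)^*\phi\to U_t^*\phi$ in $C^\infty$ along the subsequence. Lemma~\ref{lem:dual} gives $(\tilde U_t^\Lambda)^*U_t^\Lambda=\cP_\Lambda$. As the range of $\cP_\Lambda$ has finite dimension, also $\tilde U_t^\Lambda(U_t^\Lambda)^*=\cP_\Lambda$. In the limit, $\tilde U_tU_t^*\phi=\phi$.

Now let $u$ be any solution, and fix $t$ and a smooth $\phi$. Lemma~\ref{lem:dual}, applied to $v_s=\tilde U_sU_t^*\phi$, gives
\[
\langle u_t,\phi\rangle=\langle u_t,v_t\rangle=\langle u_0,U_t^*\phi\rangle .
\]
Thus $u_t=U_tu_0$. In particular $U$ does not depend on the subsequence. It is the limit along the measurable set of indices $\{\Lambda:X_\Lambda\le X+1\}$, and so it is measurable. The bounds above give \eqref{eq:loss} for $r\in\Z$, and interpolation gives it for all $r$.

\emph{(Conservative systems)} Here $\tilde U=U$. So $U_t$ is an isometry by Lemma~\ref{lem:dual}, and it is onto because $U_tU_t^*=\id$. For $r\ne0$, interpolate between $U_t\colon L^2\to L^2$ and $U_t\colon\cH^{r/\theta+2n+2}\to\cH^{r/\theta}$, with $\theta\in(0,1)$. This gives \eqref{eq:loss} with the loss $\theta(2n+2)$, and proves (1).

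For (2), let $u^\nu$ be the classical solutions for the smooth drivers. They conserve the $L^2$ norm. They are limits of their Galerkin approximations, so they satisfy \eqref{eq:davie} with $r=0$, uniformly in $\nu$. Hence they are relatively compact in $C([0,T];\cH^{-1})$, and every limit point is a solution of \eqref{eq:sto}. By uniqueness, $u_t^\nu\to U_tu_0$ weakly in $L^2$, uniformly in $t$. The path $U_tu_0$ is continuous in $L^2$, by density of smooth data, and so has compact range. Therefore
\[
\|u_t^\nu-U_tu_0\|_0^2=2\|u_0\|_0^2-2\operatorname{Re}\langle u^\nu_t,U_tu_0\rangle\to0
\]
uniformly in $t$.
\end{proof}

\subsection{A Young path without uniqueness}
From now on $(\Gamma_i)$ is the system \eqref{eq:model}. It is symmetric and conservative because $R(x)$ is unitary. We use the orthonormal basis
\[
e_{2k}=e^{\ii kx}\binom10,\qquad e_{2k+1}=e^{\ii kx}\binom01\qquad(k\in\Z),
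\]
in which $Re_j=e_{j+1}$. Call $\{j,j+1\}$ a \emph{bond}, even or odd according to the parity of $j$, and give it the weight $Q_j=\lfloor j/2\rfloor$. For $a=1,2,3$, the operator $\Gamma_a$ is block diagonal along the even bonds, and $\Gamma_{a+3}$ is block diagonal along the odd bonds. In both cases the block on $\{j,j+1\}$ is
\begin{equation}\label{eq:block}
\ii\,Q_j\,\sigma_a .
\end{equation}
The space $L^2_+$ is spanned by the $e_j$ with $j\ge2$. Since $Q_1=0$, it is invariant under all $\Gamma_i$ and $\Gamma_i^\Lambda$.

\begin{proof}[Proof of Theorem~\ref{thm:path}]
For $j\ge2$ let $\tau_j=c/(j\log^2j)$, with $c$ such that $\sum\tau_j=1$, and let $t_j=\sum_{i\ge j}\tau_i$. Put $W_0=0$. On $[t_{j+1},t_j]$ let $W$ be affine, with increment $(-1)^{Q_j}\pi/(2Q_j)$ in the coordinate $1$ if $j$ is even, and in the coordinate $4$ if $j$ is odd. The other coordinates stay constant. In each coordinate the increments alternate in sign and decrease in modulus. So $W$ is well defined, and $|W_t|\le C/j$ for $t\le t_j$.

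Let $s<t$ with $t\in[t_{j+1},t_j]$, and put $h=t-s$. If $h\le\tau_{j+1}$, then $|W_t-W_s|\le Ch\log^2j$. Otherwise $|W_t-W_s|\le C/j\le C\tau_{j+1}\log^2(e^2/\tau_{j+1})$. The function $h\log^2(e^2/h)$ increases on $(0,1]$, so in both cases we obtain the stated modulus. In particular $W$ has a canonical lift for every $\gamma<1$, by Young integration.

Solve the equation backwards from $u_1=e_2$. By \eqref{eq:block}, the propagator over $[t_{j+1},t_j]$ acts on the bond $\{j,j+1\}$ as $e^{\pm\ii\pi\sigma_1/2}=\pm\ii\sigma_1$. So $u_{t_j}$ is a unimodular multiple of $e_j$. On $[t_{j+1},t_j]$, $u_t$ is a unit vector in the span of $e_j$ and $e_{j+1}$. Hence $u_t\to0$ in $\cH^{-1}$ as $t\downarrow0$, and we put $u_0=0$. On each $[t_j,1]$, $u$ is a Galerkin solution for all large $\Lambda$. Lemma~\ref{lem:davie} gives \eqref{eq:sol}, with $r=-N-1$, uniformly in $0<s<t$. Letting $s\downarrow0$ gives it for $s=0$.
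\end{proof}

\subsection{Anomalous dissipation for \texorpdfstring{$H<1/2$}{H below 1/2}}
Let $1/4<H<1/2$. Fix $u_0\in L^2_+$ with $\|u_0\|_0=1$, and $T\ge1$. For the Galerkin solution $u_t=U_t^\Lambda u_0$ define
\[
p_t(j)=\E|\langle u_t,e_j\rangle|^2,\qquad P(j)=\int_0^Tp_t(j)\,\dd t\qquad(j\ge2).
\]
We regard $p_t$ and $P$ as measures on the integers, with total mass at most $1$ and $T$ respectively. For an interval of integers $J\subset[2,\infty)$, let $\Pi_J$ be the projection onto the span of $\{e_j:j\in J\}$. Let $J^{[k]}$ be the set of $j\ge2$ at distance at most $k$ from $J$. The main step is a bound on the variation of $P$ over a dyadic block.

\begin{prop}\label{prop:block}
For every $\eta\in(0,1)$ there are constants $k_0$ and $C$, independent of $u_0$ and $T$, such that the following holds. Let $\lambda\ge2$ be an integer, $I=[\lambda,2\lambda)\cap\Z$ and $\tilde I=I^{[k_0]}$. For all $\alpha\in(0,1]$ and $\Lambda\ge2\lambda+k_0$,
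\begin{equation}\label{eq:var}
\sum_{j\in I}|P(j+1)-P(j)|\le\frac\alpha\lambda\,P(\tilde I)+\frac C\alpha\,(\lambda T)^{6\eta}\,\lambda^{1-1/H}.
\end{equation}
\end{prop}

\begin{proof}
Fix an integer $K\ge5+4/\eta$ and put $k_0=2K^2+2$. Constants depend only on $H$, $\gamma$ and $\eta$. We choose
\[
\delta=(\lambda T)^{-\eta},\qquad\tau=(\delta/\lambda)^{1/H},\qquad\varepsilon=\frac\tau{\lambda T}.
\]
Since $1/H<4$, these satisfy
\begin{equation}\label{eq:param}
\lambda\tau^H=\delta\le1,\qquad T\delta^{K-1}\le\tau,\qquad\log(1+1/\varepsilon)\le C\delta^{-2}.
\end{equation}
All operators act on $\cP_\Lambda L^2_+$, and we write $\Gamma_i$ for $\Gamma_i^\Lambda$. The truncation does not affect the bonds that meet $\tilde I$. The weight of each such bond is either zero or lies in $[\lambda/C_0,C_0\lambda]$, for a constant $C_0$.

\medskip\noindent
\emph{Step 1: three matrix inequalities.} Let $\rho\ge0$ with $\tr\rho\le1$. For an interval $J\subset\tilde I$ put
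\[
\cD_J(\rho)=\frac1\lambda\sum_{i=1}^6\tn{\Pi_J[\Gamma_i,\rho]\Pi_J}.
\]
This quantity increases with $J$ and is bounded by a constant. Let
\[
\mathcal B=\{(1,2),(2,3),(3,1),(4,5),(5,6),(6,4)\}.
\]
Whenever the intervals involved lie in $\tilde I$, we claim that
\begin{align}
\tn{\Pi_J(\ad_w\rho)\Pi_J}&\le C\lambda^{|w|}\,\cD_{J^{[|w|-1]}}(\rho)\qquad(1\le|w|\le K),\label{eq:a}\\
\cD_J(\rho)&\le C\lambda^{-2}\sum_{(a,b)\in\mathcal B}\tn{\Pi_{J^{[1]}}\big[[\Gamma_a,\Gamma_b],\rho\big]\Pi_{J^{[1]}}},\label{eq:b}\\
\sum_{j\in I}|\rho_{j+1,j+1}-\rho_{jj}|&\le C\,\cD_{I^{[1]}}(\rho).\label{eq:c}
\end{align}

The $\Gamma_i$ are skew-Hermitian and tridiagonal. So $\ad_i=[\Gamma_i,\cdot\,]$, and $\Pi_J\Gamma_i=\Pi_J\Gamma_i\Pi_{J^{[1]}}$ has norm at most $C\lambda$. Removing the outer commutators one at a time gives \eqref{eq:a}.

For \eqref{eq:b}, let $(a,b,c)$ be a cyclic permutation of $(1,2,3)$. Let $J'\subset J^{[1]}$ be the union of the even bonds that meet $J$. Then $\Pi_{J'}$ commutes with $\Gamma_1,\Gamma_2,\Gamma_3$. By \eqref{eq:block}, the Hermitian matrix $y=\frac\ii2\lambda^{-2}[\Gamma_a,\Gamma_b]\Pi_{J'}$ has blocks $(Q_j/\lambda)^2\sigma_c$. Choose an odd function $f\in C_c^\infty(\R)$ with $f(z)=z^{1/2}$ on $[C_0^{-2},C_0^2]$. Then $\Gamma_c\Pi_{J'}=\ii\lambda f(y)$. Put $\rho'=\Pi_{J'}\rho\Pi_{J'}$. Duhamel's formula gives $\tn{[e^{\ii ty},\rho']}\le|t|\,\tn{[y,\rho']}$, and Fourier inversion then gives
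\[
\lambda^{-1}\tn{\Pi_{J'}[\Gamma_c,\rho]\Pi_{J'}}=\tn{[f(y),\rho']}\le C\,\tn{[y,\rho']}.
\]
The operators $\Gamma_4,\Gamma_5,\Gamma_6$ are treated in the same way with the odd bonds. The bond $\{1,2\}$, of weight zero, is then replaced by $\{2\}$. This proves \eqref{eq:b}.

For \eqref{eq:c}, take $i=1$ if $j$ is even and $i=4$ if $j$ is odd. The $(j,j+1)$ entry of $[\Gamma_i,\rho]$ is $\ii Q_j(\rho_{j+1,j+1}-\rho_{jj})$, and $Q_j\ge\lambda/3$ for $j\in I$. The sum of the moduli of the entries on one diagonal of a matrix is at most its trace norm. This proves \eqref{eq:c}.

\medskip\noindent
\emph{Step 2: one time step.} Fix $t_0\in[0,\tau)$, and realise $B$ as in Lemma~\ref{lem:loops}. This does not change $p_t$, which depends only on the law of $B$. Let $U_l$ be the unitary Galerkin propagator from $t_l$ to $t_{l+1}$, and put
\[
\rho_l=\E[u_{t_l}u_{t_l}^*\mid Z],\qquad F_l^{ab}=\E[\chi_l^{ab}\,U_l\rho_lU_l^*\mid Z],\qquad \Phi_l=\sum_{(a,b)\in\mathcal B}\tn{\Pi_{\tilde I}F_l^{ab}\Pi_{\tilde I}} .
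\]
Given $Z$, the matrix $U_l$ and the vector $u_{t_l}$ are independent, by Lemma~\ref{lem:loops}(1). Hence
\begin{equation}\label{eq:markov}
\rho_{l+1}=\E[U_l\rho_lU_l^*\mid Z].
\end{equation}

Let $x_l=\lambda\tau^\gamma\|\bB\|_{\gamma;[t_l,t_{l+1}]}$. By scaling, $x_l$ has the law of $\delta\|\bB\|_{\gamma;[0,1]}$, so $\E x_l^q\le C_q\delta^q$ for all $q$. Write $\bA^k$ and $\bB^w$ for the increments over $[t_l,t_{l+1}]$. Let $\Pi=\Pi_{J^{[1]}}$, where $J^{[K]}\subset\tilde I$. Lemma~\ref{lem:davie} with $r=0$, together with \eqref{eq:ext}, gives
\[
\Big\|\Pi\Big(U_l-\sum_{k\le K}\bA^k\Big)\Big\|\le Cx_l^{K+1},\qquad\|\Pi\bA^k\|\le Cx_l^k .
\]
We insert this on both sides of $\rho_l$ and use the shuffle identity \eqref{eq:shuffle}:
\[
\Big\|\Pi\Big(U_l\rho_lU_l^*-\sum_{|w|\le K}\bB^w\ad_w\rho_l\Big)\Pi\Big\|_{\rm tr}\le C\big(x_l^{K+1}+x_l^{2K+2}\big).
\]
Multiply the matrix inside the norm by $\chi_l^{ab}$, and take the conditional expectation given $Z$. By Lemma~\ref{lem:loops}(2), the words of length at most two contribute exactly
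\[
c_0\tau^{2H}\,\Pi\big[[\Gamma_b,\Gamma_a],\rho_l\big]\Pi ,\qquad\text{where }\tau^{2H}=\delta^2\lambda^{-2}.
\]
The longer words are estimated by \eqref{eq:a} and $|\bB^w|\le C(x_l/\lambda)^{|w|}$. Summing over $\mathcal B$ and using \eqref{eq:b}, we obtain
\[
\delta^2\,\cD_J(\rho_l)\le C\Phi_l+C\omega_l\,\cD_{J^{[K]}}(\rho_l)+C\,\E\big[x_l^{K+1}+x_l^{2K+2}\,\big|\,Z\big],
\]
where $\omega_l=\E[x_l^3+x_l^K\mid Z]$.

We have $\E\omega_l^q\le C_q\delta^{3q}$ for all $q\ge1$, and therefore $\E[\omega_l;\,\omega_l>\delta^{5/2}]\le C\delta^{K+1}$. Since $\cD$ is bounded, taking expectations gives
\[
\E\cD_J(\rho_l)\le C\delta^{-2}\,\E\Phi_l+C\delta^{1/2}\,\E\cD_{J^{[K]}}(\rho_l)+C\delta^{K-1}.
\]
We apply this inequality $2K$ times, starting from $J=I^{[1]}$. By the choice of $k_0$, all the intervals stay inside $\tilde I$. The last occurrence of $\cD$ carries the factor $C\delta^K$. With \eqref{eq:c} and $p_{t_l}(j)=\E(\rho_l)_{jj}$, we conclude that
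\begin{equation}\label{eq:step}
\sum_{j\in I}|p_{t_l}(j+1)-p_{t_l}(j)|\le C\delta^{-2}\,\E\Phi_l+C\delta^{K-1}.
\end{equation}

\medskip\noindent
\emph{Step 3: summation in time.} Apply Lemma~\ref{lem:ent}, conditionally on $Z$, to the random matrix $U_l\rho_lU_l^*$. Its entropy is $\cS(\rho_l)$, and its conditional mean is $\rho_{l+1}$ by \eqref{eq:markov}. So
\[
\Phi_l^2\le C\big(\tr(\Pi_{\tilde I}\rho_{l+1})+\varepsilon\lambda\big)\big(\cS(\rho_l)-\cS(\rho_{l+1})\big).
\]
The last factor telescopes. By \eqref{eq:entbound} and \eqref{eq:param}, its sum over $l$ is at most $C\delta^{-2}$. Cauchy--Schwarz now gives
\[
\sum_{l:\,t_l<T}\E\Phi_l\le C\delta^{-1}\Big(\sum_{l:\,t_l<T}\big(p_{t_{l+1}}(\tilde I)+\varepsilon\lambda\big)\Big)^{1/2}.
\]
We sum \eqref{eq:step} over these $l$ and integrate over $t_0\in[0,\tau)$. The times $t_l$ then sweep out $[0,T)$. Moreover $\int_\tau^{T+\tau}p_t(\tilde I)\,\dd t\le P(\tilde I)+\tau$ and $\varepsilon\lambda T=\tau$. Using Cauchy--Schwarz in $t_0$, and \eqref{eq:param} for the error term, we obtain
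\[
\sum_{j\in I}|P(j+1)-P(j)|\le C\delta^{-3}\tau^{1/2}\big(P(\tilde I)+2\tau\big)^{1/2}+C\tau\le\frac\alpha\lambda P(\tilde I)+\frac C\alpha\,\delta^{-6}\lambda\tau .
\]
Since $\tau\le\lambda^{-1/H}$, this is \eqref{eq:var}.
\end{proof}

\begin{cor}\label{cor:smooth}
Let $0<s<\frac1{2H}-1$ and $\eta>0$. There is a constant $C$ such that, for all $u_0\in L^2_+$, $T\ge1$ and $L\in\mathbb N$,
\[
\limsup_{\Lambda\to\infty}\ \E\int_0^T\|\cP_LU_t^\Lambda u_0\|_s^2\,\dd t\le C\,T^\eta\,\|u_0\|_0^2 .
\]
\end{cor}

\begin{proof}
Let $\|u_0\|_0=1$. Take a subsequence which realises the upper limit and along which $P(j)$ converges for every $j$. Denote the limit again by $P$. It has mass at most $T$, and it satisfies \eqref{eq:var} for all $\lambda$. We use \eqref{eq:var} with a parameter $\eta'$ such that $6\eta'\le\eta$ and $2s+2-1/H+6\eta'<0$.

For $\mu\ge1$ put
\[
I_\mu=[2^\mu,2^{\mu+1}),\qquad a_\mu=2^{-\mu}P(I_\mu),\qquad b_\mu=T^{6\eta'}2^{\mu(1-1/H+6\eta')}.
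\]
Since $P(j)\to0$, each $P(j)$ with $j\in I_\mu$ is at most the total variation of $P$ on $[2^\mu,\infty)$. So \eqref{eq:var} gives, for some constant $\mu_0$,
\[
a_\mu\le\sum_{\mu'\ge\mu}\Big(C\alpha\max_{|\mu''-\mu'|\le\mu_0}a_{\mu''}+\frac C\alpha\,b_{\mu'}\Big).
\]
For $\varsigma>0$ let $\beta_\mu=b_\mu+\varsigma2^{-\mu}$ and $A=\sup_\mu a_\mu/\beta_\mu$. Then $A<\infty$, because $a_\mu\le T2^{-\mu}$. Both terms of $\beta_\mu$ decrease geometrically. Hence $A\le C\alpha A+C/\alpha$, with $C$ independent of $\varsigma$ and $T$.

Choose $\alpha$ small and let $\varsigma\to0$. This gives $a_\mu\le Cb_\mu$, that is,
\[
P(I_\mu)\le CT^\eta\,2^{\mu(2-1/H+6\eta')}.
\]
It remains to multiply by $2^{2s\mu}$ and to sum over $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bad}]
\emph{(Dissipation)} We treat a finite family $\mathcal G\subset L^2_+$ of initial data at once. Apply Corollary~\ref{cor:smooth} with $\eta/2$. For each $L$ we can then choose $\Lambda_L\ge L$ such that
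\[
X_L=\sum_{i=0}^L2^{-i\eta}\sum_{g\in\mathcal G}\int_0^{2^i}\|\cP_LU_t^{\Lambda_L}g\|_s^2\,\dd t
\]
has expectation at most $C\sum_{g\in\mathcal G}\|g\|_0^2$. By Fatou's lemma, $X=2^\eta\liminf X_L$ satisfies a bound of the same form.

For almost every path, choose a subsequence which realises the lower limit and which yields a Galerkin limit $V$, by Proposition~\ref{prop:exist}. Weak lower semicontinuity gives
\begin{equation}\label{eq:family}
\sum_{g\in\mathcal G}\int_0^T\|V_tg\|_s^2\,\dd t\le X\,T^\eta\qquad\text{for all }T\ge1 .
\end{equation}
The case $\mathcal G=\{u_0\}$ is part (1).

\emph{(Non-uniqueness)} Fix $T>0$ and admissible values of $s$ and $\eta$. We first show that, almost surely, some Galerkin limit loses energy before time $T$. Let $k\in\mathbb N$ and $\mathcal G=\{e_2,\dots,e_{4k+1}\}$, so that $\E X\le Ck$. The operator $V_t$ is a contraction of $L^2_+$, and $\cP_k$ has rank $2k$ on this space. So $\sum_{g\in\mathcal G}\|\cP_kV_tg\|_0^2\le2k$.

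Suppose that $\|V_tg\|_0=1$ for all $g\in\mathcal G$ and all $t\le T$. Then a total energy of at least $2k$ lies at frequencies above $k$, and $\sum_{g\in\mathcal G}\|V_tg\|_s^2\ge2k^{1+2s}$. By \eqref{eq:family}, this forces $X\ge c_Tk^{1+2s}$, an event of probability at most $C_Tk^{-2s}$. As $k$ is arbitrary, there are almost surely a Galerkin limit $V$, a vector $g$ and a time $t\le T$ with $\|V_tg\|_0<\|g\|_0$.

Apply this to the reversed motion $B_{T-t}-B_T$, which has the law of $B$. Its Galerkin solutions are time reversals of Galerkin solutions for $\bB$. Their weak limits are therefore time reversals of solutions for $\bB$, as in the proof of Proposition~\ref{prop:exist}. So almost surely there is a solution $w$ on $[0,T]$, bounded in $L^2$, with $\|w_{t_*}\|_0<\|w_T\|_0$ for some $t_*<T$.

By Proposition~\ref{prop:exist} there is a solution $v$ on $[t_*,T]$ with $v_{t_*}=w_{t_*}$ and $\|v_t\|_0\le\|w_{t_*}\|_0$ for all $t$. Put $u=0$ on $[0,t_*]$ and $u=w-v$ on $[t_*,T]$. For $t'<t_*<t$, the remainder of $u$ over $[t',t]$ equals its remainder over $[t_*,t]$. Hence $u$ is a solution on $[0,T]$. It satisfies $u_0=0$, and $u_T\ne0$ because $\|v_T\|_0<\|w_T\|_0$.
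\end{proof}

\begin{rem}
The proof of Theorem~\ref{thm:good} uses $H\ge1/2$ only through Proposition~\ref{prop:mean}. Theorem~\ref{thm:bad} therefore shows that, for $1/4<H<1/2$, the mean $\E V_t$ of a linear rough differential equation admits no bound, locally uniform in time, in terms of $d$ and the norms of the Hermitian parts of its coefficients alone.
\end{rem}

\end{document}
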